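\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=green,urlcolor=magenta]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Id}{I_d}
\newcommand{\Tr}{\mathrm{Tr}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\title{A Uniform Local Central Limit Theorem\\ in the Log-Concave Case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Let $f_n$ be the density of the mean of $n$ independent samples from a log-concave probability measure on $\R^d$ with Cramér transform $\Lambda^*$. We prove that, at every interior point $x$ of the support,
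\[
 f_n(x)=\Big(\frac{n}{2\pi}\Big)^{d/2}\sqrt{\det\nabla^2\Lambda^*(x)}\;e^{-n\Lambda^*(x)+\varepsilon},
 \qquad |\varepsilon|\leq C\,\frac{d\log(2n)}{n},
\]
where $C$ is universal and $n,d$ are arbitrary. For $n\geq Cd$ the logarithm can be omitted, and the order $d/n$ is optimal. Thus the rate of the entropic central limit theorem also holds pointwise, on the whole support. The case $n=1$ is the slicing theorem. The proof combines an interpolation between two entropy minimization problems with a sign symmetry of the Helffer--Sjöstrand formula.
\end{abstract}

\section{Introduction and preliminaries}\label{sec:intro}
Let $X_1,X_2,\ldots$ be independent random vectors with a common log-concave law $\mu$ on $\R^d$. Log-concave measures are always assumed to have a density. We write $\mu^n$ for the law of $\frac1{\sqrt n}\sum_{i=1}^nX_i$, $\rho_n$ for its density, $\gamma$ for the standard Gaussian measure and $H(\cdot|\cdot)$ for the relative entropy. The letters $C,c$ denote positive universal constants which may change from line to line.

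Suppose first that $\mu$ is isotropic, that is, centered with identity covariance. By a theorem of Barron \cite{Bar86}, $H(\mu^n|\gamma)$ tends to $0$. In dimension one the rate $1/n$ is due to Artstein, Ball, Barthe and Naor \cite{Art04} and to Johnson and Barron \cite{Joh04}. The dependence on the dimension was studied in \cite{Cou19,Eld20,Den26}, and Maitre \cite{Mai26} recently obtained the bound
\begin{equation}\label{eq:maitre}
 H(\mu^n|\gamma)\leq C\,\frac dn ,
\end{equation}
whose order is optimal.

The estimate \eqref{eq:maitre} controls an average of $\log\rho_n$. Here we ask for the value of $\log\rho_n$ at a given point, with the same precision. In high dimension this is a different matter, because the average only sees a thin shell. For instance, if $\mu$ is the isotropic uniform measure on a Euclidean ball, then $H(\mu|\gamma)=O(\log (2d))$, whereas $\log\frac{d\mu}{d\gamma}(0)=H(\mu|\gamma)-d/2$.

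Away from the origin, the Gaussian density has to be replaced by the saddlepoint approximation of Daniels \cite{Dan54}. Let now $\mu$ be any log-concave probability measure, let $\Omega$ be the interior of its support, and put
\[
 \Lambda(\theta)=\log\int_{\R^d} e^{\langle\theta,y\rangle}\mu(dy),\qquad
 \Lambda^*(x)=\sup_\theta\big\{\langle\theta,x\rangle-\Lambda(\theta)\big\}.
\]
The set $\{\Lambda<\infty\}$ is open, and $\nabla\Lambda$ maps it diffeomorphically onto $\Omega$. So for every $x\in\Omega$ there is exactly one tilt $\mu_x(dy)=e^{\langle\theta,y\rangle-\Lambda(\theta)}\mu(dy)$ with barycenter $x$. Its covariance matrix is $\Sigma_x=(\nabla^2\Lambda^*(x))^{-1}$. The saddlepoint approximation to the density $f_n$ of the mean $\overline X_n=\frac1n\sum_{i=1}^nX_i$ is
\[
 g_n(x)=\Big(\frac{n}{2\pi}\Big)^{d/2}\frac{e^{-n\Lambda^*(x)}}{\sqrt{\det\Sigma_x}},\qquad x\in\Omega .
\]

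In fixed dimension, the uniformity of this approximation in $x$ was investigated by Daniels himself, by Jensen \cite{Jen91} and by Barndorff-Nielsen and Klüppelberg \cite{Bar99}. In growing dimension, Tang and Reid \cite{Tan25} obtained a relative error of order $d^3/n$, and Katsevich \cite{Kat25} improved it to $d^2/n$. These two results do not require log-concavity, but they assume bounds on the derivatives of $\Lambda$ and on the decay of the characteristic function. Bobkov and Götze \cite{Bob25} proved local Berry--Esseen bounds with additive errors, whose constants grow exponentially with $d$. Related pointwise Gaussian estimates were found by Eldan and Klartag \cite{Eld08} for typical marginals of convex bodies, and by Barvinok and Hartigan \cite{Bar10} for volumes of polytopes. For an arbitrary log-concave measure and arbitrary $n$ and $d$, the only bound we know of is $|\log(f_n/g_n)|\leq Cd$. It is equivalent to the positive answer to Bourgain's slicing problem, due to Klartag and Lehec \cite{Kla25}.

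We prove that $n$ summands divide this error by $n$, up to a logarithm.
\begin{theorem}\label{thm:main}
Let $\mu$ be a log-concave probability measure on $\R^d$. For every $n\geq1$,
\[
 \sup_{x\in\Omega}\left|\log\frac{f_n(x)}{g_n(x)}\right|\leq C\,\frac{d\log(2n)}{n}.
\]
If $n\geq Cd$, the left-hand side is at most $Cd/n$.
\end{theorem}

For a product of exponential distributions, the left-hand side is at least $d/(13n)$ for all $n$ and $d$ (Remark \ref{rem:optimal}). Hence the second bound is optimal, and $f_n/g_n\to1$ uniformly over all log-concave measures and all points if and only if $d=o(n)$. The first bound is optimal up to the factor $\log(2n)$, which we have not been able to remove when $n<Cd$. Integration gives a non-asymptotic form of Cramér's theorem that includes the prefactor:
\[
 \Prob(\overline X_n\in E)=e^{O(d\log(2n)/n)}\int_{E\cap\Omega}g_n(x)\,dx
 \qquad\text{for every Borel set }E .
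\]

Tilts and affine images of log-concave measures are log-concave. For this reason Theorem \ref{thm:main} is equivalent to a statement about a single point.
\begin{theorem}\label{thm:origin}
Let $\mu$ be an isotropic log-concave probability measure on $\R^d$. For every $n\geq1$,
\[
 \left|\log\frac{d\mu^n}{d\gamma}(0)\right|\leq C\,\frac{d\log(2n)}{n}.
\]
If $n\geq Cd$, the left-hand side is at most $Cd/n$.
\end{theorem}

We give two consequences. For a measure $\nu$ with density $\rho$, let $h_\alpha(\nu)=\frac1{1-\alpha}\log\int\rho^\alpha$ be its Rényi entropy, and let $h_\infty(\nu)=-\log\|\rho\|_\infty$. If $\nu$ is isotropic, its isotropic constant is $L_\nu=\|\rho\|_\infty^{1/d}$.
\begin{corollary}\label{cor:renyi}
Let $\mu$ be isotropic and log-concave. For every $n\geq1$ and every $\alpha\in\{2,3,\ldots,\infty\}$,
\[
 |h_\alpha(\mu^n)-h_\alpha(\gamma)|\leq C\,\frac{d\log(2n)}{n}.
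\]
In particular, $\big|\sqrt{2\pi}\,L_{\mu^n}-1\big|\leq C\log(2n)/n$.
\end{corollary}
So the number of convolutions needed to bring the isotropic constant close to its Gaussian value does not depend on the dimension. The second consequence is a high-dimensional counterpart of the conditional limit theorem of Diaconis and Freedman \cite{Dia88}. It holds for every value of the mean.
\begin{corollary}\label{cor:conditional}
Let $\mu$ be log-concave, $x\in\Omega$ and $1\leq k\leq n/2$. The law of $(X_1,\ldots,X_k)$ given $\overline X_n=x$ has a density with respect to $\mu_x^{\otimes k}$, and this density is bounded by
$\exp\big(\frac dn(k+C\log (2n))\big)$.
\end{corollary}

When $n$ is much smaller than $d$, the Fourier integral for $\rho_n(0)$ is carried by frequencies at which the cumulant expansion need not converge. We therefore impose the constraint $\sum X_i=0$ gradually, through a quadratic penalty. The penalized measures are log-concave, and we compute the covariance of the sum under them with a relative error $O(1/n)$ in operator norm. The entropic bound \eqref{eq:maitre} then allows us to pass from a strong penalty to the exact constraint.

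Section \ref{sec:tools} collects the known results that we use. Section \ref{sec:covariance} contains the covariance estimate. In Section \ref{sec:density} we build the interpolation and identify its endpoints. The theorems and their corollaries are proved in Section \ref{sec:bounds}.

\section{Log-concave measures and their tilts}\label{sec:tools}
We write $|\cdot|$ for the Euclidean norm of a vector and for the Hilbert--Schmidt norm of a matrix or tensor, $\|\cdot\|$ for the operator norm, and $h$ for the Shannon entropy.

Our main external input is the Kannan--Lovász--Simonovits inequality, proved in \cite[Theorem 1.1]{Biz26} and \cite{Son26}; see also \cite{Bal26}. There is a universal constant $K\geq1$ such that
\begin{equation}\label{eq:kls}
 \Var_\nu(f)\leq K\,\|\Cov(\nu)\|\int|\nabla f|^2\,d\nu
\end{equation}
for every log-concave probability measure $\nu$, in any dimension, and every locally Lipschitz $f\in L^2(\nu)$. It is also shown in \cite{Biz26} that the cumulant tensors $\kappa_m=\nabla^m\Lambda(0)$ of an isotropic log-concave measure satisfy
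\begin{equation}\label{eq:cumulants}
 |\kappa_m(u,\cdot,\ldots,\cdot)|\leq C^{m}(m-1)!\,|u|,\qquad m\geq2,\ u\in\R^d .
\end{equation}
This second inequality is needed only in the range $n\geq Cd$ and in Remark \ref{rem:gaussian}.

Every isotropic log-concave density $\rho$ on $\R^d$ satisfies
\begin{equation}\label{eq:slicing}
 (2\pi e)^{-d/2}\leq\rho(0)\leq\|\rho\|_\infty\leq C^d .
\end{equation}
The upper bound is the slicing theorem \cite{Kla25}. The lower bound follows from Jensen's inequality $\log\rho(0)\geq\int\rho\log\rho$, since $\gamma$ maximizes the entropy among isotropic measures.

As in \cite[Section 2]{Biz26}, let $\mathcal A$ be the class of smooth functions all of whose derivatives grow at most polynomially. A potential $V$, and the probability measure proportional to $e^{-V}$, are called \emph{regular} if $V\in\mathcal A$ and $aI\preccurlyeq\nabla^2V\preccurlyeq bI$ for some $a,b>0$. None of our estimates depends on $a$ or $b$.

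\begin{lemma}\label{lem:reduction}
Theorems \ref{thm:main} and \ref{thm:origin} both follow from Theorem \ref{thm:origin} for regular measures.
\end{lemma}
\begin{proof}
An isotropic log-concave measure $\mu$ is a weak limit of regular isotropic measures $\mu_j$, see \cite[Section 2]{Biz26}. Then $\mu_j^n\to\mu^n$ weakly. For log-concave measures this implies that the densities converge in the interior of the support of the limit, and in particular at $0$. This gives Theorem \ref{thm:origin} in general.

Next, let $\mu$ be log-concave, let $x\in\Omega$ and $\theta=\nabla\Lambda^*(x)$. The mean of $n$ samples from $\mu_x$ has density $y\mapsto e^{n(\langle\theta,y\rangle-\Lambda(\theta))}f_n(y)$. Let $\nu$ be the image of $\mu_x$ under $y\mapsto\Sigma_x^{-1/2}(y-x)$, which is isotropic and log-concave. Evaluating at $y=x$, we find
\[
 e^{n\Lambda^*(x)}f_n(x)=\frac{n^{d/2}}{\sqrt{\det\Sigma_x}}\,\frac{d\nu^n}{dy}(0),
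 \qquad\text{that is,}\qquad
 \frac{f_n(x)}{g_n(x)}=\frac{d\nu^n}{d\gamma}(0).\qedhere
\]
\end{proof}

\section{A variational formula for the covariance}\label{sec:covariance}
Let $\eta$ be a regular measure on $\R^N$ with potential $U$. For a vector field $v:\R^N\to\R^N$ with components in $\mathcal A$, let $Dv$ be its Jacobian matrix and set
\[
 \cQ_\eta(v)=\int\Big(\langle\nabla^2U\,v,v\rangle+|Dv|^2\Big)d\eta .
\]
The next lemma is a form of the Helffer--Sjöstrand representation \cite{Hel94}. Choosing test fields in formulas of this kind is the method of \cite{Bal03,Art04} for the Fisher information.

\begin{lemma}\label{lem:hs}
For every $m\in\R^N$,
\[
 \langle\Cov(\eta)^{-1}m,m\rangle=\min\Big\{\cQ_\eta(v)\ :\ \int v\,d\eta=m\Big\}.
\]
\end{lemma}
\begin{proof}
Let $b=\Cov(\eta)^{-1}m$, let $\bar x$ be the barycenter of $\eta$, and let $L=\Delta-\langle\nabla U,\nabla\rangle$. By \cite[Lemma 2.1]{Biz26}, every function of $\mathcal A$ with mean zero can be written as $-L\phi$ with $\phi\in\mathcal A$. Take $\phi$ with $-L\phi=\langle b,x-\bar x\rangle$ and put $u=\nabla\phi$. Integrating this equation against the coordinate functions gives $\int u\,d\eta=\Cov(\eta)b=m$. Differentiating it gives $-Lu+\nabla^2U\,u=b$. After an integration by parts, the bilinear form associated with $\cQ_\eta$ therefore satisfies
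\[
 \cQ_\eta(u,v)=\Big\langle b,\int v\,d\eta\Big\rangle\qquad\text{for all }v .
\]
So $\cQ_\eta(u)=\langle b,m\rangle$, and $\cQ_\eta(v)=\cQ_\eta(u)+\cQ_\eta(v-u)$ whenever $v$ has mean $m$.
\end{proof}

From now on $n\geq2$. For $x=(x_1,\ldots,x_n)\in(\R^d)^n$ we write
\[
 S(x)=\frac1{\sqrt n}\sum_{i=1}^nx_i .
\]
A measure $\eta$ on $(\R^d)^n$ is \emph{exchangeable} if it is invariant under permutations of $x_1,\ldots,x_n$. To such a measure we attach the two $d\times d$ matrices
\[
 A_\eta=\Cov_\eta(S),\qquad B_\eta=\Cov_\eta(x_1).
\]
The diagonal blocks of $\Cov(\eta)$ equal $B_\eta$, and the other blocks equal $(A_\eta-B_\eta)/(n-1)$. Hence $\Cov(\eta)$ acts as $A_\eta$ on the vectors $(e,\ldots,e)$, and it acts blockwise as $(nB_\eta-A_\eta)/(n-1)$ on the kernel of $S$. It follows that
\begin{equation}\label{eq:blocks}
 A_\eta\preccurlyeq nB_\eta,\qquad \|\Cov(\eta)\|\leq\max\big\{\|A_\eta\|,\,2\|B_\eta\|\big\}.
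\end{equation}

We are interested in exchangeable measures of the form
\begin{equation}\label{eq:gibbs}
 \eta(dx)\propto\exp\Big(-\sum_{i=1}^nV(x_i)-\frac12\langle TS(x),S(x)\rangle\Big)dx,
\end{equation}
where $V$ is regular and $T\succcurlyeq0$. For a field $v=(v_1,\ldots,v_n)$ with $v_i:(\R^d)^n\to\R^d$, we have
\begin{equation}\label{eq:split}
 \cQ_\eta(v)=\cQ_0(v)+\E_\eta\langle TS(v),S(v)\rangle,\qquad
 \cQ_0(v)=\sum_{i=1}^n\E_\eta\Big[\langle\nabla^2V(x_i)v_i,v_i\rangle+|Dv_i|^2\Big].
\end{equation}
Here $Dv_i$ is the derivative with respect to all the variables. Lemma \ref{lem:hs} gives, for $e\in\R^d$,
\begin{equation}\label{eq:inverse}
 \langle A_\eta^{-1}e,e\rangle=\min\big\{\cQ_\eta(v)\ :\ \E_\eta v_i=e/\sqrt n\ \text{ for all }i\big\}.
\end{equation}
If $e\neq0$, every admissible field has $\cQ_0(v)>0$ and $\E_\eta S(v)=e$. By Jensen's inequality,
\begin{equation}\label{eq:strict}
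 A_\eta^{-1}\succ T .
\end{equation}

The following proposition is the key step. It says that $A_\eta$ is almost what it would be if $V$ were quadratic, whatever the dimension.

\begin{proposition}\label{prop:covariance}
Let $\eta$ be given by \eqref{eq:gibbs}, and assume that $T=tB_\eta^{-1}$ for some $t>0$. Then
\[
 \Big(1-\frac{3K}n\Big)(1+t)B_\eta^{-1}\preccurlyeq A_\eta^{-1}\preccurlyeq\Big(1+\frac{3K}n\Big)(1+t)B_\eta^{-1}.
\]
\end{proposition}
\begin{proof}
Applying $B_\eta^{-1/2}$ to every $x_i$, we may assume that $B_\eta=\Id$ and $T=t\Id$. By \eqref{eq:strict}, $\|A_\eta\|\leq1/t$. By \eqref{eq:kls} and \eqref{eq:blocks}, $\eta$ satisfies a Poincaré inequality with constant $P=K(2+1/t)$, and
\begin{equation}\label{eq:tP}
 t(1+P)\leq3K(1+t).
\end{equation}
Fix a unit vector $e\in\R^d$.

We start with the upper bound. The law $\eta_1$ of $x_1$ has potential $V+W$, where
\[
 W(z)=-\log\int e^{-t|z+y|^2/(2n)}\,\pi(dy)
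\]
and $\pi$ is the $(n-1)$-fold convolution of $e^{-V}$. By Prékopa's theorem, $W$ is convex. Its derivatives of order at least two are expressed by cumulants of $(t/n)$-uniformly log-concave measures, so they are bounded. Thus $\eta_1$ is regular, with covariance $\Id$. Lemma \ref{lem:hs} provides a field $u$ on $\R^d$ with $\int u\,d\eta_1=e$ and $\cQ_{\eta_1}(u)=1$.

Take $v_i(x)=u(x_i)/\sqrt n$. Since $W$ is convex, $\cQ_0(v)\leq\cQ_{\eta_1}(u)=1$. The Poincaré inequality, applied to the components of $S(v)=\frac1n\sum_iu(x_i)$, gives
\[
 \E_\eta|S(v)|^2\leq1+\frac Pn\int|Du|^2d\eta_1\leq1+\frac Pn .
\]
By \eqref{eq:split} and \eqref{eq:inverse},
\begin{equation}\label{eq:upper}
 \langle A_\eta^{-1}e,e\rangle\leq1+t+\frac{tP}{n}.
\end{equation}

For the lower bound, let $v$ be the minimizer in \eqref{eq:inverse}, so that
\begin{equation}\label{eq:lower}
 \langle A_\eta^{-1}e,e\rangle\geq\cQ_0(v)+t .
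\end{equation}
Let $\sigma_1,\ldots,\sigma_n$ be independent symmetric signs, and let $v^\sigma=(\sigma_1v_1,\ldots,\sigma_nv_n)$. The form $\cQ_0$ does not see the signs: $\cQ_0(v^\sigma)=\cQ_0(v)$. The mean of $v^\sigma$ is the unit vector $m^\sigma=(\sigma_1e,\ldots,\sigma_ne)/\sqrt n$. By Lemma \ref{lem:hs} and the inequality $1/s\geq2-s$ for $s>0$,
\[
 \cQ_0(v)+t\,\E_\eta|S(v^\sigma)|^2\geq\langle\Cov(\eta)^{-1}m^\sigma,m^\sigma\rangle
 \geq2-\langle\Cov(\eta)m^\sigma,m^\sigma\rangle .
\]
We average over $\sigma$. The right-hand side becomes $2-\langle B_\eta e,e\rangle=1$, and $|S(v^\sigma)|^2$ becomes $|v|^2/n$. By the Poincaré inequality, $\E_\eta|v|^2\leq1+P\,\cQ_0(v)$. Therefore
\[
 \cQ_0(v)+\frac tn\big(1+P\,\cQ_0(v)\big)\geq1 .
\]
If $\cQ_0(v)\leq1$, this yields $\cQ_0(v)\geq1-t(1+P)/n$. If $\cQ_0(v)>1$, the same inequality is obvious. We conclude by \eqref{eq:tP}, \eqref{eq:upper} and \eqref{eq:lower}.
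\end{proof}

\section{A variational formula for the density}\label{sec:density}
In this section $\mu(dx)=e^{-V(x)}dx$ is regular and isotropic. Proposition \ref{prop:covariance} requires a penalty $T$ adapted to the covariance of the very measure that it defines. We obtain such a penalty from a minimization problem. The idea of interpolating a free energy while matching second moments comes from statistical physics; see Opper and Winther \cite{Opp05}.

Let $\psi(s)=s$ for $s\leq1$ and $\psi(s)=1+\log s$ for $s\geq1$. This function is $C^1$, and for $s>0$,
\begin{equation}\label{eq:psi}
 s\psi'(s)=\min\{s,1\},\qquad\psi(s)\geq1+\log s .
\end{equation}
For $t\geq0$, $A\succcurlyeq0$ and $B\succ0$, put
\[
 F_t(A,B)=\frac12\log\det B+\frac12\Tr\,\psi(M),\qquad M=tB^{-1/2}AB^{-1/2}.
\]
Its differential in $(A,B)$ is $\frac12\Tr(T\,dA)+\frac12\Tr(Q\,dB)$, where
\begin{equation}\label{eq:gradient}
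 T=tB^{-1/2}\psi'(M)B^{-1/2},\qquad Q=B^{-1/2}\big(\Id-M\psi'(M)\big)B^{-1/2}.
\end{equation}
This is immediate at $B=\Id$, and the general case follows from $F_t(GAG^T,GBG^T)=F_t(A,B)+\log|\det G|$. By \eqref{eq:psi}, $T$ and $Q$ are positive semi-definite. So $F_t$ is non-decreasing in both arguments. We define
\begin{equation}\label{eq:phi}
 \Phi(t)=\inf_\eta\Big\{H(\eta|\mu^{\otimes n})+F_t(A_\eta,B_\eta)\Big\},
\end{equation}
where $\eta$ runs over the centered exchangeable probability measures on $(\R^d)^n$ with $H(\eta|\mu^{\otimes n})<\infty$. These have finite second moments, because $\mu$ has Gaussian tails.

\begin{lemma}\label{lem:minimizer}
For $t>0$ the infimum in \eqref{eq:phi} is attained. Every minimizer $\eta$ has the form \eqref{eq:gibbs}, with some regular potential in place of $V$ and with $T=tB_\eta^{-1}$. Moreover $tA_\eta\prec B_\eta$.
\end{lemma}
\begin{proof}
Let $\eta_1$ be the first marginal of $\eta$. Since Gaussian measures maximize the entropy for a given covariance,
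\begin{equation}\label{eq:coercive}
 \frac1nH(\eta|\mu^{\otimes n})\geq H(\eta_1|\mu)\geq\min V-\frac12\log\det(2\pi eB_\eta).
\end{equation}
As $F_t(A,B)\geq\frac12\log\det B$ and $n\geq2$, the relative entropy is bounded along a minimizing sequence, and so are the second moments. Pass to a subsequence along which the measures converge weakly to some $\eta$ and the two covariance matrices converge. The measure $\eta$ is centered and exchangeable. By Fatou's lemma, $A_\eta$ and $B_\eta$ are dominated by the limiting matrices. Since the relative entropy is lower semicontinuous and $F_t$ is continuous and monotone, $\eta$ is a minimizer.

Let now $\eta$ be any minimizer, let $T,Q$ be given by \eqref{eq:gradient} at $(A_\eta,B_\eta)$, and set
\[
 q(x)=\frac12\langle TS(x),S(x)\rangle+\frac1{2n}\sum_{i=1}^n\langle Qx_i,x_i\rangle .
\]
Choose $\theta$ so that $S$ has mean zero under $\eta'\propto e^{\langle\theta,S\rangle-q}\mu^{\otimes n}$. This is possible because the law of $S$ under $e^{-q}\mu^{\otimes n}$ is log-concave with full support. The measure $\eta'$ is exchangeable, hence centered. Compare $\eta$ with $(1-s)\eta+s\eta'$, use the convexity of the relative entropy, and let $s\to0$. This gives
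\[
 H(\eta|\mu^{\otimes n})+\E_\eta q\leq H(\eta'|\mu^{\otimes n})+\E_{\eta'}q .
\]
The left-hand side minus the right-hand side equals $H(\eta|\eta')$. Hence $\eta=\eta'$. Since $Q\succcurlyeq0$, this measure has the form \eqref{eq:gibbs} with a regular potential.

By \eqref{eq:strict} we have $T\prec A_\eta^{-1}$, which means $M\psi'(M)\prec\Id$. By \eqref{eq:psi}, $M\prec\Id$. Thus $\psi'(M)=\Id$ and $T=tB_\eta^{-1}$.
\end{proof}

The derivative of $\Phi$ can now be computed. It plays the role that the De Bruijn identity plays for the entropy.

\begin{proposition}\label{prop:derivative}
If $n\geq6K$, then for every $t\geq0$,
\[
 \Big|\Phi(t)-\Phi(0)-\frac d2\log(1+t)\Big|\leq\frac{3Kd}{n}\log(1+t).
\]
\end{proposition}
\begin{proof}
By \eqref{eq:psi} and \eqref{eq:blocks}, for every admissible $\eta$,
\[
 0\leq\partial_tF_t(A_\eta,B_\eta)\leq\frac12\Tr(B_\eta^{-1}A_\eta)\leq\frac{nd}2,
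\]
and the middle inequality is an equality when $tA_\eta\prec B_\eta$. So $\Phi$ is Lipschitz on $[0,\infty)$. Let $t>0$ be a point of differentiability, and let $\eta$ be a minimizer at $t$. The function $s\mapsto H(\eta|\mu^{\otimes n})+F_s(A_\eta,B_\eta)$ lies above $\Phi$ and touches it at $t$. Therefore
\[
 \Phi'(t)=\frac12\Tr(B_\eta^{-1}A_\eta).
\]
By Lemma \ref{lem:minimizer} and Proposition \ref{prop:covariance}, every eigenvalue of $(1+t)B_\eta^{-1}A_\eta$ lies within $6K/n$ of $1$. It remains to integrate in $t$.
\end{proof}

We next relate $\Phi$ at a large time to the density at the origin. This is where \eqref{eq:maitre} is used. It is essential that the time does not depend on $d$.

\begin{lemma}\label{lem:large}
Let $t_n=1+(n^2-1)^2$. Then
\[
 0\leq\Phi(t_n)-\frac d2\log t_n+\log\frac{d\mu^n}{d\gamma}(0)\leq C\,\frac dn .
\]
\end{lemma}
\begin{proof}
Let $\eta$ be admissible in \eqref{eq:phi}. We use the data processing inequality, and then Jensen's inequality for the concave function $\log\rho_n$ and the centered vector $S$:
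\[
 H(\eta|\mu^{\otimes n})\geq-h(S_\#\eta)-\E_\eta\log\rho_n(S)\geq-\frac12\log\det(2\pi eA_\eta)-\log\rho_n(0).
\]
By \eqref{eq:psi}, $F_t(A,B)\geq\frac12\log\det(etA)$, with equality if $B=tA$. Adding the two inequalities proves the lower bound.

For the upper bound we construct a competitor. Let $\nu$ be the probability measure on $E=\ker S$ with density $\rho_n(0)^{-1}\prod_ie^{-V(x_i)}$ with respect to the Lebesgue measure of $E$. It is log-concave and exchangeable. Its first marginal $\nu_1$ is log-concave and centered, with a positive definite covariance matrix $\Sigma$. The entropy of $\nu$ in $E$ is
\begin{equation}\label{eq:fiber}
 h(\nu)=n\int V\,d\nu_1+\log\rho_n(0).
\end{equation}
Let $X\sim\nu$ and $Y\sim\nu_1^{\otimes n}$ be independent, let $\lambda=n^{-2}$, and let $\eta$ be the law of
\[
 Z=(1-\lambda)X+\lambda Y .
\]
This measure is centered and exchangeable, and $S(Z)=\lambda S(Y)$. Hence
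\[
 A_\eta=\lambda^2\Sigma,\qquad B_\eta=\big((1-\lambda)^2+\lambda^2\big)\Sigma=t_nA_\eta .
\]
Let $\Pi$ be the orthogonal projection onto $E$. By the chain rule, and because conditioning decreases entropy,
\[
 h(Z)\geq h(\lambda S(Y))+h(\Pi Z\mid Y)=h(\lambda S(Y))+h(\nu)+(n-1)d\log(1-\lambda).
\]
By \eqref{eq:maitre} applied to the isotropic image of $\nu_1$,
\[
 h(\lambda S(Y))\geq\frac12\log\det(2\pi eA_\eta)-C\,\frac dn .
\]
Both $X_1$ and $Y_1$ have law $\nu_1$, so $\E V(Z_1)\leq\int V\,d\nu_1$ by convexity. Together with \eqref{eq:fiber} and $-(n-1)\log(1-\lambda)\leq2/n$, we obtain
\[
 H(\eta|\mu^{\otimes n})=n\,\E V(Z_1)-h(Z)\leq-\frac12\log\det(2\pi eA_\eta)-\log\rho_n(0)+C\,\frac dn .
\]
Since $F_{t_n}(A_\eta,B_\eta)=\frac12\log\det(et_nA_\eta)$, the upper bound follows.
\end{proof}

To estimate $\Phi(0)$, we need to know how much entropy it costs to shrink the covariance of $\mu$. This is a small-ball estimate, of the type that Dafnis and Paouris \cite{Daf10} related to the slicing problem. We include a proof because we need the quadratic dependence on $\beta$.

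\begin{lemma}\label{lem:small}
Let $0<\beta\leq1/(4K)$. For every probability measure $\nu$ on $\R^d$ with $H(\nu|\mu)<\infty$,
\[
 H(\nu|\mu)+\frac\beta2\log\det\Cov(\nu)\geq-2Kd\beta^2 .
\]
Consequently, $-2Kd/n\leq\Phi(0)\leq0$ if $n\geq4K$.
\end{lemma}
\begin{proof}
Let $\mathcal P$ be the space of polynomials of degree at most two, modulo constants. Choose $a>0$ with $\nabla^2V\succcurlyeq a\Id$, and let $\mathcal U=\{q\in\mathcal P:\nabla^2q\succ-a\Id\}$. For $q\in\mathcal U$, the probability measure $\nu_q\propto e^{-q}\mu$ is log-concave. Let $m_q$ and $\Sigma_q$ be its mean and covariance, let $\gamma_q$ be the Gaussian measure with the same mean and covariance, and let
\[
 \Gamma(q)=\frac12\langle\Sigma_q^{-1}(x-m_q),x-m_q\rangle\in\mathcal P
\]
be the potential of $\gamma_q$. The map $\Gamma$ is smooth on $\mathcal U$. We equip $\mathcal P$ with the norm $\|p\|_q^2=\Var_{\gamma_q}(p)$, for which $\|\Gamma(q)\|_q^2=d/2$.

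In coordinates where $\nu_q$ is isotropic, write $p=\langle b,x\rangle+\langle Gx,x\rangle$ with $G$ symmetric. By \eqref{eq:kls},
\[
 \Var_{\nu_q}(p)\leq K\big(|b|^2+4|G|^2\big)\leq2K\|p\|_q^2 .
\]
The measures $\gamma_q$ and $\nu_q$ give the same integral to any polynomial $p'$ of degree at most two. Differentiating this identity in the direction $p$ gives $\Cov_{\gamma_q}(p',D\Gamma(q)p)=\Cov_{\nu_q}(p',p)$. Hence
\begin{equation}\label{eq:dgamma}
 \|D\Gamma(q)p\|_q\leq2K\|p\|_q .
\end{equation}

Since $\beta<1$, the compactness argument of Lemma \ref{lem:minimizer} shows that the functional in the statement has a minimizer $\nu$. Let $m$ and $\Sigma$ be its mean and covariance. For any other $\nu'$,
\[
 \log\det\Cov(\nu')\leq\log\det\Sigma-d+\int\langle\Sigma^{-1}(x-m),x-m\rangle\,d\nu',
\]
with equality for $\nu'=\nu$. So $\nu$ also minimizes $H(\nu'|\mu)+\frac\beta2\int\langle\Sigma^{-1}(x-m),x-m\rangle d\nu'$. This means that $\nu=\nu_q$, where $q=\beta\,\Gamma(q)$.

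We follow this solution of the equation $q=r\Gamma(q)$ as $r$ decreases from $\beta$. By \eqref{eq:dgamma}, the operator $rD\Gamma(q)$ has norm at most $1/2$. The implicit function theorem gives a smooth branch $q(r)$, along which $\dot q=\Gamma(q)+rD\Gamma(q)\dot q$. Thus $\|\dot q\|_q\leq\sqrt{2d}$, and
\begin{equation}\label{eq:speed}
 |\Sigma_q^{-1/2}\dot m_q|^2+\frac12\big|\Sigma_q^{-1/2}\dot\Sigma_q\Sigma_q^{-1/2}\big|^2
 =\|D\Gamma(q)\dot q\|_q^2\leq8K^2d .
\end{equation}
By \eqref{eq:speed} and Grönwall's lemma, $m_q$, $\Sigma_q$ and $\Sigma_q^{-1}$ converge at the left endpoint of the branch. So $q=r\Gamma(q)$ converges to a convex polynomial, which belongs to $\mathcal U$ and solves the equation. The branch therefore extends to $r=0$, where $q=0$ and $\Sigma_q=\Id$. By \eqref{eq:speed} and the Cauchy--Schwarz inequality, $|\frac{d}{dr}\log\det\Sigma_q|\leq4Kd$. Hence $\log\det\Sigma\geq-4Kd\beta$. As $H(\nu|\mu)\geq0$, this proves the first claim.

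For the second claim, recall that $F_0(A,B)=\frac12\log\det B$. The choice $\eta=\mu^{\otimes n}$ gives $\Phi(0)\leq0$. The lower bound follows from the first inequality in \eqref{eq:coercive} and from the first claim with $\beta=1/n$.
\end{proof}

\section{Bound on pointwise convergence in the log-concave case}\label{sec:bounds}
\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:origin}]
By Lemma \ref{lem:reduction}, it is enough to prove Theorem \ref{thm:origin} for a regular measure $\mu$. If $n<6K$, the first bound follows from \eqref{eq:slicing} applied to $\mu^n$. If $n\geq6K$, Lemma \ref{lem:large}, Proposition \ref{prop:derivative} and Lemma \ref{lem:small} give
\[
 \left|\log\frac{d\mu^n}{d\gamma}(0)\right|
 \leq C\,\frac dn+\frac d2\log\Big(1+\frac1{t_n}\Big)+\frac{3Kd}{n}\log(1+t_n)+\frac{2Kd}{n}.
\]
Since $n\leq t_n\leq n^4$, this proves the first bound.

\medskip
We now assume that $n\geq C_0d$, where $C_0$ is a large universal constant, and prove the second bound. Let $\hat\mu$ be the characteristic function of $\mu$. By Fourier inversion,
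\begin{equation}\label{eq:fourier}
 \frac{d\mu^n}{d\gamma}(0)=(2\pi)^{-d/2}\int_{\R^d}\hat\mu(\xi/\sqrt n)^n\,d\xi .
\end{equation}
We split the integral along the boundary of the ball $\mathcal B=\{|\xi|\leq\delta\sqrt n\}$, where $\delta$ is a small universal constant. By \eqref{eq:cumulants}, the cumulant series converges on $\mathcal B$. There we have
\[
 \hat\mu(\xi/\sqrt n)^n=e^{-|\xi|^2/2+R(\xi)+iJ(\xi)},\qquad
 R(\xi)+iJ(\xi)=\sum_{m\geq3}\frac{i^m\,n^{1-m/2}}{m!}\,\kappa_m(\xi,\ldots,\xi),
\]
where $R$ is real and even, and $J$ is real and odd. We claim that on $\mathcal B$, for every unit vector $u$,
\begin{equation}\label{eq:derivatives}
 |\nabla^2R|+|\nabla^2J|\leq C\,\frac{|\xi|}{\sqrt n},\qquad
 |\Delta\partial_uJ|\leq C\sqrt{\frac dn},\qquad
 |\Delta^2R|\leq C\,\frac dn .
\end{equation}
To see this, differentiate the series term by term. Whenever at least one argument of $\kappa_m$ is $\xi$ or $u$, we can apply \eqref{eq:cumulants}, and each Laplacian costs a factor $|\Id|=\sqrt d$. The resulting series converge geometrically if $\delta$ is small. The only term not covered by this argument is the term $m=4$ of $\Delta^2R$. It equals
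\[
 \frac1n\sum_{j,k}\kappa_4(e_j,e_j,e_k,e_k)=\frac1n\big(\Var(|X_1|^2)-2d\big),
\]
which is $O(d/n)$ by \eqref{eq:kls}. This proves \eqref{eq:derivatives}.

For $s\in[0,1]$, let $Z_s=\int_{\mathcal B}e^{-|\xi|^2/2+sR(\xi)}d\xi$, and let $\E_s$, $\Var_s$ and $\Cov_s$ refer to the corresponding probability measure on $\mathcal B$. If $\delta$ is small enough, \eqref{eq:derivatives} shows that this even measure is $\frac12$-uniformly log-concave. So it satisfies a Poincaré inequality with constant $2$, and $\E_s|\xi|^2\leq2d$. As $\nabla R$ is odd, two applications of this inequality give
\begin{equation}\label{eq:varR}
 \Var_s(R)\leq2\,\E_s|\nabla R|^2\leq4\,\E_s|\nabla^2R|^2\leq C\,\frac dn .
\end{equation}

At $s=0$ the measure is rotation invariant, with $\E_0|\xi|^2\leq d$ and $\E_0|\xi|^4\leq3d^2$. Let $\bar f(r)$ denote the mean of a function $f$ on the sphere of radius $r$. Then $\bar f'(r)$ is $r/d$ times the mean of $\Delta f$ on the ball of radius $r$. The functions $\partial_uJ$, $\Delta R$ and $R$ vanish at the origin, so
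\[
 |\overline{\partial_uJ}(r)|\leq\frac{r^2}{2d}\sup_{\mathcal B}|\Delta\partial_uJ|,\qquad
 |\bar R(r)|\leq\frac{r^4}{8d^2}\sup_{\mathcal B}|\Delta^2R| .
\]
Therefore $|\E_0\partial_uJ|\leq C\sqrt{d/n}$ and $|\E_0R|\leq Cd/n$.

The first two derivatives of $\log Z_s$ are $\E_sR$ and $\Var_s(R)$. Moreover $(2\pi)^{-d/2}Z_0=\gamma(\mathcal B)=1-O(d/n)$ by Markov's inequality. With \eqref{eq:varR}, this gives
\begin{equation}\label{eq:modulus}
 (2\pi)^{-d/2}Z_1=1+O(d/n).
\end{equation}
Next we control the phase. By \eqref{eq:derivatives}, $\Var_s(\partial_uJ)\leq Cd/n$. Hence
\[
 \Big|\frac{d}{ds}\E_s\partial_uJ\Big|=|\Cov_s(\partial_uJ,R)|\leq C\,\frac dn ,
\]
and so $|\E_1\nabla J|\leq C\sqrt{d/n}$. Since $J$ is odd,
\[
 \E_1J^2\leq2\,\E_1|\nabla J|^2\leq2|\E_1\nabla J|^2+4\,\E_1|\nabla^2J|^2\leq C\,\frac dn .
\]
Together with \eqref{eq:modulus}, this shows that the contribution of $\mathcal B$ to \eqref{eq:fourier} is
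\[
 (2\pi)^{-d/2}Z_1\,\E_1\cos J=1+O(d/n).
\]

It remains to bound the integral outside $\mathcal B$. Every one-dimensional marginal $Y$ of $\mu$ has a density bounded by a universal constant, and $|Y|\leq2$ with probability at least $3/4$. Hence, for $r\geq\delta$ and any $\varphi\in\R$, the distance from $rY-\varphi$ to $2\pi\mathbb Z$ is at least $c$ with probability at least $1/2$. It follows that $|\hat\mu(\xi)|\leq e^{-c}$ for $|\xi|\geq\delta$. Let $k=\lfloor n/4\rfloor$. By Plancherel's identity and by \eqref{eq:slicing} applied to $\mu^k$,
\[
 \int_{\R^d\setminus\mathcal B}|\hat\mu(\xi/\sqrt n)|^n\,d\xi
 \leq e^{-cn/2}\int_{\R^d}|\hat\mu(\xi/\sqrt n)|^{2k}\,d\xi
 =e^{-cn/2}\Big(\frac nk\Big)^{d/2}(2\pi)^d\int\rho_k^2
 \leq C^de^{-cn/2}.
\]
This is at most $C/n$ when $C_0$ is large enough. Thus $\frac{d\mu^n}{d\gamma}(0)=1+O(d/n)$. Increasing $C_0$ if necessary, we may take logarithms, and the second bound follows.
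\end{proof}

\begin{remark}\label{rem:optimal}
Let $\mu$ be the product of $d$ standard exponential distributions. Then $f_n$ is a product of gamma densities, $\Lambda^*(x)=\sum_j(x_j-1-\log x_j)$, and for every $x\in(0,\infty)^d$,
\[
 \frac{f_n(x)}{g_n(x)}=\left(\frac{\sqrt{2\pi n}\,(n/e)^n}{n!}\right)^d .
\]
By Stirling's inequalities, $d/(12n+1)\leq-\log(f_n/g_n)\leq d/(12n)$. So the order $d/n$ cannot be improved in any range of $n$ and $d$.
\end{remark}

\begin{remark}\label{rem:gaussian}
If $\mu$ is isotropic, \eqref{eq:cumulants} gives $|\nabla^2\Lambda(\theta)-\Id|\leq C|\theta|$ for $|\theta|\leq c$. Hence $\Lambda^*(y)=|y|^2/2+O(|y|^3)$ and $\log\det\Sigma_y=O(\sqrt d\,|y|)$ for $|y|\leq c$. Theorem \ref{thm:main} then takes the classical Gaussian form
\[
 \left|\log\frac{d\mu^n}{d\gamma}(x)\right|\leq C\left(\frac{d\log(2n)}{n}+\frac{\sqrt d\,|x|+|x|^3}{\sqrt n}\right),
 \qquad|x|\leq c\sqrt n,
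\]
again without the logarithm when $n\geq Cd$.
\end{remark}

We finish with the two corollaries.

\begin{proof}[Proof of Corollary \ref{cor:renyi}]
Let $\alpha\geq2$ be an integer, and let $Y_1,\ldots,Y_\alpha$ be independent with law $\mu^n$. The density at the origin of $(Y_1-Y_\alpha,\ldots,Y_{\alpha-1}-Y_\alpha)$ is $\int\rho_n^\alpha$. This vector is a normalized sum of $n$ independent copies of a centered log-concave vector in $\R^{(\alpha-1)d}$. Its covariance matrix is the same as in the case $\mu=\gamma$. After a linear change of variables, Theorem \ref{thm:origin} gives
\[
 (\alpha-1)\,|h_\alpha(\mu^n)-h_\alpha(\gamma)|\leq C\,\frac{(\alpha-1)d\log(2n)}{n}.
\]
Letting $\alpha\to\infty$ proves the case $\alpha=\infty$. The last assertion follows because $L_\nu=e^{-h_\infty(\nu)/d}$ and $L_\gamma=1/\sqrt{2\pi}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conditional}]
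The conditional law does not change if $\mu$ is replaced by $\mu_x$. By affine invariance we may thus assume that $x=0$ and that $\mu=\mu_x$ is isotropic. The density in question is then
\[
 (x_1,\ldots,x_k)\longmapsto\Big(\frac{n}{n-k}\Big)^{d/2}\,\frac{1}{\rho_n(0)}\,
 \rho_{n-k}\Big(-\frac{x_1+\cdots+x_k}{\sqrt{n-k}}\Big).
\]
Since $k\leq n/2$, the first factor is at most $e^{dk/n}$. By Corollary \ref{cor:renyi} with $\alpha=\infty$ and by Theorem \ref{thm:origin}, we have $\|\rho_{n-k}\|_\infty/\rho_n(0)\leq e^{Cd\log(2n)/n}$.
\end{proof}

\end{document}
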